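\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Convexity and the Hamiltonian Seifert conjecture]{How much convexity
does the Hamiltonian Seifert conjecture need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hypersurface in $\R^{2n}$ has a closed characteristic
whenever the sum of its $n$ smallest principal curvatures is positive. Such a
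hypersurface need not be of contact type. The number $n$ cannot be replaced by
$n+4$: we construct smooth counterexamples to the Hamiltonian Seifert conjecture
which are $(n+4)$-convex and arbitrarily close to being convex in the
scale-invariant sense. In particular, positive scalar curvature forces a closed
characteristic in $\R^4$, but not in $\R^{2n}$ for $n\geq 6$. We also construct
smooth counterexamples which bound star-shaped domains.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask which curvature conditions force a closed hypersurface in
$\R^{2n}$ to carry a closed characteristic. The answer turns out to be
``convexity in half of the directions''. We prove an existence theorem under this
hypothesis and construct counterexamples showing that it is sharp up to an
additive constant.

Some hypothesis is necessary. Seifert's question about closed orbits of
non-singular flows was answered in the negative by Wilson, \cite{Wi}, in higher
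dimensions and by Schweitzer, \cite{Schw}, and K. Kuperberg, \cite{Ku}, on $S^3$.
Its Hamiltonian version, the Hamiltonian Seifert conjecture, fails as well. For
$2n\geq 6$, smooth closed hypersurfaces in $\R^{2n}$ without closed
characteristics come from the work of Ginzburg, \cite{Gi95,Gi97}, Herman,
\cite{He}, and Kerman, \cite{Ke}. Ginzburg and G\"urel found a $C^2$-smooth one
in $\R^4$, \cite{GG:ann,GG:full}. All of these are obtained by inserting small
plugs, and the constructions give no control of curvature.

In the positive direction, closed characteristics exist on convex hypersurfaces by
a theorem of Weinstein, \cite{We}, and on strictly star-shaped ones by a theorem of
Rabinowitz, \cite{Ra}. Viterbo, \cite{Vi}, extended both results to hypersurfaces
of contact type. For a general proper Hamiltonian one has only the almost
existence theorem of Hofer--Zehnder and Struwe, \cite{HZ,St}, which says nothing
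about an individual level.

We show that the hypotheses of Weinstein and Rabinowitz behave quite differently.
Convexity can be relaxed to $n$-convexity, which takes us outside the class of
contact type hypersurfaces, but not to $(n+4)$-convexity. Strict star-shapedness
cannot be relaxed even to star-shapedness.

Several ingredients are borrowed. Bounding the period of an orbit by its index
through a Sturm-type comparison is the method of \cite{GG:WM}; see also \cite{As}.
The relation between the second fundamental form and the rotation of the
linearized flow is used for convex hypersurfaces in \cite{HWZ,CE}, and length
bounds in the convex case go back to \cite{CW}. The notion of Lagrangian convexity
is taken from Harvey and Lawson, \cite{HL}. Our plugs use Wilson's mirror symmetry
and, as in \cite{He,Ke}, trap orbits on tori with irrational flows. The main new
point of the construction is that a plug can be made convex in $n-3$ of the $n$
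momenta, even though the mirror symmetry turns convexity into concavity. The
star-shaped example should be seen as a refinement of Cieliebak's aperiodic
hypersurfaces of confoliation type, \cite{Ci}.

Our answer is not complete. We do not settle the case of $k$-convex hypersurfaces
for $k=n+1$, $n+2$, $n+3$. The first of these contains the problem for
Hamiltonians convex in all momenta; see Remark \ref{rmk:gap}. We also do not
improve the smoothness of the example from \cite{GG:ann,GG:full}.

\section{Main Results}
\label{sec:main}

We identify $\R^{2n}$ with $\C^n$ and denote by $\sigma$ and $J$ the standard
symplectic and complex structures. Hamiltonian vector fields are defined by
$i_{X_H}\sigma=-dH$, so that $X_H=J\nabla H$. The characteristics of a regular
level of $H$ are the orbits of $X_H$ on it.

Let $\Sigma\subset\R^{2n}$ be a closed connected hypersurface, smooth unless
stated otherwise. We denote by $\II$ its second fundamental form, with the sign
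that makes it positive on spheres, and by
$$
\kappa_1\leq\kappa_2\leq\dots\leq\kappa_{2n-1}
$$
the principal curvatures. One says that $\Sigma$ is \emph{$k$-convex} if
$\kappa_1+\dots+\kappa_k>0$ everywhere. This condition becomes weaker as $k$
grows, from strict convexity for $k=1$ to mean convexity for $k=2n-1$. Set
$$
\Lambda(x)=\min\big\{\tr(\II|_L)\mid L\subset T_x\Sigma
\text{ is a Lagrangian subspace of }\R^{2n}\big\}.
$$
Since $\dim L=n$, we have $\Lambda\geq\kappa_1+\dots+\kappa_n$.

\begin{Theorem}
\label{thm:exist}
Assume that $\Lambda>0$ on $\Sigma$; for instance, let $\Sigma$ be $n$-convex.
Then $\Sigma$ has a closed characteristic $\gamma$ such that
\begin{equation}
\label{eq:bound}
\int_\gamma\Lambda\,ds\leq 2\pi n,
\end{equation}
where $s$ is the arc length.
\end{Theorem}

For round spheres \eqref{eq:bound} is an equality. The theorem does not follow
from \cite{Vi}: for every $n\geq 3$ there are $n$-convex spheres which are not of
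contact type (Example \ref{ex:noncontact}).

\begin{Theorem}
\label{thm:counter}
For every $n\geq 5$ and $\eta>0$ there is a $C^\infty$-embedded sphere
$S^{2n-1}\subset\R^{2n}$, isotopic to the round one, which has no closed
characteristics and satisfies
$$
\kappa_{n+4}>0\quad\text{and}\quad \kappa_1\geq-\eta\,\kappa_{n+4}
$$
at every point.
\end{Theorem}

In particular, the hypothesis $\Lambda>0$ in Theorem \ref{thm:exist} cannot be
weakened to $\Lambda>-\eta\|\II\|$ for any $\eta>0$ when $n\geq5$. The two
theorems combine as follows.

\begin{Corollary}
\label{cor:main}
\begin{enumerate}
\item[(i)] The Hamiltonian Seifert conjecture holds for $k$-convex hypersurfaces
in $\R^{2n}$ when $k\leq n$, and fails when $n+4\leq k\leq 2n-1$.
\item[(ii)] It holds for hypersurfaces of positive scalar curvature in $\R^4$,
and fails for such hypersurfaces in $\R^{2n}$ when $n\geq 6$.
\end{enumerate}
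\end{Corollary}

\begin{proof}
For (i), take $\eta<1/(2n)$ in Theorem \ref{thm:counter}. For (ii), let
$S_1=\sum\kappa_i$ and $S_2=\sum_{i<j}\kappa_i\kappa_j$; the scalar curvature is
$2S_2$. If $S_2>0$, then $S_1^2>\sum\kappa_i^2$. Thus $S_1$ never vanishes, and it
is positive because it is so at a point farthest from the origin. Hence
$S_1>\kappa_{2n-1}$. For $n=2$ this means that $\kappa_1+\kappa_2>0$.

If $n\geq 6$, at least two principal curvatures in Theorem \ref{thm:counter} are
not smaller than $K=\kappa_{n+4}$. Let $S^+$ be the sum of the positive ones.
Then $S_2\geq S^+K/2-2n\eta KS^+$, which is positive for small $\eta$.
\end{proof}

Theorem \ref{thm:counter} will be derived from a statement invariant under linear
symplectic maps. Let $U\subset\R^{2n}$ be a linear subspace. We call a cooriented
hypersurface \emph{$U$-convex} if $\II$ is positive definite on $U\cap T_x\Sigma$
at every point $x$. In terms of a defining function $H$ which increases in the
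direction of the coorientation,
\begin{equation}
\label{eq:Uconvex}
0\neq\xi\in U,\quad dH_x(\xi)=0\quad\Longrightarrow\quad\Hess H_x(\xi,\xi)>0
\end{equation}
for all $x\in\Sigma$. On compact sets this condition is $C^2$-open.

\begin{Theorem}
\label{thm:U}
Let $n\geq 4$ and let $U\subset\R^{2n}$ be an isotropic subspace of dimension
$n-3$. Then there is a $U$-convex $C^\infty$-embedded sphere in $\R^{2n}$ without
closed characteristics. It can be taken isotopic and $C^0$-close to an ellipsoid.
\end{Theorem}

Our last result concerns the hypothesis of Rabinowitz. Recall that a hypersurface
is strictly star-shaped if every ray from the origin meets it exactly once and
transversely.

\begin{Theorem}
\label{thm:star}
For every $n\geq 3$ there is a $C^\infty$-embedded sphere in $\R^{2n}$ which meets
every ray from the origin exactly once and has no closed characteristics. It is
transverse to the rays outside finitely many tori, and it is a $C^\infty$-limit of
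strictly star-shaped hypersurfaces.
\end{Theorem}

\begin{Remark}
\label{rmk:gap}
By Lemma \ref{lemma:squeeze} below, a compact regular level of a Hamiltonian with
positive definite Hessian in all $n$ momenta becomes $(n+1)$-convex after a linear
symplectic change of variables. Such Hamiltonians include those of a charge in an
electromagnetic field. They have periodic orbits on almost all levels,
\cite{Co,AB}, but to our knowledge existence on every level in $\R^{2n}$ is open.
Theorem \ref{thm:U} shows that convexity in all but three momenta is not enough.
\end{Remark}

\begin{Remark}
Theorem \ref{thm:exist} holds for $C^2$-hypersurfaces too. Indeed, one can
approximate $\Sigma$ in the $C^2$-topology by smooth hypersurfaces and use the
length bound \eqref{eq:bound} to pass to the limit. Thus no $C^2$-counterexample
in $\R^4$ is $2$-convex or has positive scalar curvature.
\end{Remark}

Theorem \ref{thm:exist} is proved in Section \ref{sec:exist}. In Section
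\ref{sec:embedding} we reduce Theorems \ref{thm:counter} and \ref{thm:U} to the
existence of a $U$-convex plug. That plug is constructed in Section
\ref{sec:plug}, where we also prove Theorem \ref{thm:star}.

\section{Existence of closed characteristics}
\label{sec:exist}

For a one-periodic orbit $x$ of a Hamiltonian $F\colon\R^{2n}\to\R$, we denote by
$$
\mathcal A_F(x)=-\int_D\sigma+\int_0^1F(x(t))\,dt
$$
its action, where $D$ is a disk bounded by $x$, and by $\Delta(x)$ its mean index,
\cite{SZ}. The only input from Floer theory is the following known fact.

\begin{Proposition}
\label{prop:selector}
For every ball $B\subset\R^{2n}$ there is a constant $E$ with the following
property. Every smooth function $F\geq0$, $F\not\equiv 0$, supported in $B$ has a
one-periodic orbit $x$ with
$$
0<\mathcal A_F(x)\leq E\quad\text{and}\quad|\Delta(x)|\leq 2n .
$$
\end{Proposition}

To extract this from the literature, embed $B$ in a standard torus so large that
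$B$ is displaceable in it. Let $c(F)$ be the action selector of Schwarz associated
with the fundamental class. It is positive for $F$ as above, and it is bounded by
a constant depending only on the displacement energy of $B$; see
\cite{Sc,FGS,Gi05}. It is the action of a contractible one-periodic orbit which is
a limit of non-degenerate orbits, for nearby Hamiltonians, of Conley--Zehnder
index $n$. The mean index of this orbit therefore lies in $[0,2n]$; see
\cite{GG:gap}.

We compute mean indices by following a Lagrangian subspace. Let $\Phi(t)$ be the
linearized flow along $x$ and let $\xi_1,\dots,\xi_n$ be a basis of any Lagrangian
subspace. Write
$$
\det\nolimits_\C\big(\Phi(t)\xi_1,\dots,\Phi(t)\xi_n\big)=\rho(t)e^{i\vartheta(t)}
$$
with $\rho>0$ and $\vartheta$ continuous. Then, see \cite{BG},
\begin{equation}
\label{eq:mean}
|\Delta(x)|=\lim_{k\to\infty}\frac{|\vartheta(k)-\vartheta(0)|}{\pi k}.
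\end{equation}

\begin{Lemma}
\label{lemma:rotation}
Assume that $\dot\Phi=JS(t)\Phi$ with $S(t)$ symmetric, and let $L(t)$ be the span
of the vectors $\Phi(t)\xi_j$. Then $\dot\vartheta(t)=\tr\big(S(t)|_{L(t)}\big)$.
\end{Lemma}

\begin{proof}
A real change of the basis $\xi_j$ does not affect $\dot\vartheta$. So we may
assume that at the given moment the vectors $e_j=\Phi(t)\xi_j$ are orthonormal.
Since $L(t)$ is Lagrangian, they form a unitary basis of $\C^n$. The logarithmic
derivative of the determinant is then
$\sum_j\big(\langle JSe_j,e_j\rangle+i\langle JSe_j,Je_j\rangle\big)$. Its
imaginary part is $\sum_j\langle Se_j,e_j\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $H$ be the signed distance to $\Sigma$, negative inside. It is smooth near
$\Sigma$ and $|\nabla H|=1$ there. Hence $X_H$ has unit length, and $\Hess H$
restricts to the second fundamental form on each level $\Sigma_h=\{H=h\}$.
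Defining $\Lambda$ on each level as before, we get a continuous function near
$\Sigma$. Thus $\Lambda\geq\Lambda_0>0$ on $\{0\leq H\leq\eps_0\}$ for some
$\eps_0>0$.

Fix a ball $B$ containing $\{H\leq\eps_0\}$ in its interior, and let $E$ be given
by Proposition \ref{prop:selector}. For $0<\eps<\eps_0$, choose a smooth function
$f$ with $f=E+1$ on $(-\infty,0]$, $f=0$ on $[\eps,\infty)$ and $f'<0$ on
$(0,\eps)$. The constant orbits of $F=f(H)$ have action $0$ or $E+1$. Therefore
the orbit $x$ from the proposition is non-constant and lies on some level
$\Sigma_h$ with $0<h<\eps$. We have $x(t)=\gamma_\eps(-Tt)$, where $T=|f'(h)|>0$
and $\gamma_\eps$ is a $T$-periodic orbit of $X_H$.

Pick a Lagrangian subspace $L\subset T_{x(0)}\Sigma_h$. On $\Sigma_h$, the flow of
$F$ for time $t$ is the flow of $H$ for time $-Tt$. So the linearized flows of $F$
and $H$ agree on $L$ up to this change of time. The images $L(s)$ of $L$ under the
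linearized flow of $H$ are Lagrangian subspaces tangent to $\Sigma_h$. By
\eqref{eq:mean} and Lemma \ref{lemma:rotation},
$$
2n\geq|\Delta(x)|=\lim_{k\to\infty}\frac1{\pi k}\int_{-kT}^0
\tr\big(\II|_{L(s)}\big)\,ds\geq\frac1\pi\int_0^T\Lambda(\gamma_\eps(s))\,ds .
$$
In particular, $T\leq 2\pi n/\Lambda_0$. The periods are also bounded away from
zero because $X_H$ does not vanish. Hence, as $\eps\to0$, a subsequence of the
orbits $\gamma_\eps$ converges to a periodic orbit of $X_H$ on $\Sigma$ satisfying
\eqref{eq:bound}. The underlying simple orbit satisfies it as well.
\end{proof}

\section{Construction of the hypersurfaces}
\label{sec:embedding}

\subsection{From $U$-convexity to $k$-convexity}
Squeezing a subspace along which a hypersurface is convex makes the corresponding
curvatures dominate all the others.

\begin{Lemma}
\label{lemma:squeeze}
Let $\Sigma$ be a closed $U$-convex hypersurface, where $\dim U=m\geq2$. Let
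$A_\eps$, $\eps>0$, be invertible linear maps preserving $U$ and $U^\perp$ such
that $A_\eps|_U=\eps\cdot\mathrm{id}$ and $\|A_\eps^{-1}|_{U^\perp}\|\leq 1$.
Then, given $\eta>0$, for all small $\eps$ the principal curvatures of
$A_\eps\Sigma$ satisfy
$$
\kappa_{2n-m+1}>0\quad\text{and}\quad\kappa_1\geq-\eta\,\kappa_{2n-m+1}.
$$
\end{Lemma}

\begin{proof}
Let $H$ be a defining function of $\Sigma$. Replace it by $H+CH^2$ with $C$ large.
By \eqref{eq:Uconvex} and compactness, we then have
$\Hess H(\xi,\xi)\geq 2c|\xi|^2$ along $\Sigma$ for all $\xi\in U$, with some
$c>0$. Set $H_\eps=H\circ A_\eps^{-1}$. For $\xi=\xi'+\xi''\in U\oplus U^\perp$,
along $A_\eps\Sigma$,
$$
\Hess H_\eps(\xi,\xi)\geq\frac{2c}{\eps^2}|\xi'|^2-\frac{2C_1}{\eps}|\xi'||\xi''|
-C_1|\xi''|^2\geq\frac{c}{\eps^2}|\xi'|^2-C_2|\xi''|^2,
$$
where $C_1$ and $C_2$ do not depend on $\eps$. The second fundamental form of
$A_\eps\Sigma$ is the restriction of $\Hess H_\eps/|\nabla H_\eps|$ to the tangent
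space. Hence $\kappa_1\geq-C_2/|\nabla H_\eps|$. The tangent space meets $U$ in
dimension at least $m-1$. By the min-max principle, the $m-1$ largest principal
curvatures are therefore at least $c/(\eps^2|\nabla H_\eps|)$. The smallest of
them is $\kappa_{2n-m+1}$.
\end{proof}

When $U$ is isotropic, $A_\eps$ can be taken symplectic: for $\eps\leq 1$, let it
be $\eps$ on $U$, $1/\eps$ on $JU$, and the identity on $(U\oplus JU)^\perp$. With
$m=n-3$, this shows that Theorem \ref{thm:U} implies Theorem \ref{thm:counter}.

\begin{Example}
\label{ex:noncontact}
Let $n\geq 3$. Write $\R^{2n}=\R^{n-1}_p\times\R^{n-1}_q\times\C_z$ and consider
$$
H=\tfrac12|p-a(q)|^2+\tfrac12|q|^2+\tfrac12|z|^2-1 .
$$
Here $a$ is a compactly supported one-form which equals $2\,d\phi$ near the unit
circle in the $(q_1,q_2)$-plane, and $\phi$ is the polar angle. The level
$\{H=0\}$ is a sphere. It is $U$-convex for the $(n+1)$-dimensional subspace
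$U=\{q=0\}$. By Lemma \ref{lemma:squeeze}, its image $\Sigma$ under
$(p,q,z)\mapsto(\eps p,q/\eps,\eps z)$ is $n$-convex for small $\eps$.

On $\{z=0\}$ this map is symplectic, and $\{z=0\}$ is invariant under both
characteristic flows. Near the unit circle the equation of motion is
$\ddot q=-q$. So this circle, traversed in either direction with unit speed, gives
a closed characteristic. The integrals of $p\,dq$ over these two orbits are
$2\pi+4\pi$ and $2\pi-4\pi$. Any two primitives of $\sigma|_\Sigma$ differ by an
exact form, and hence none of them has a constant sign on the characteristics.
Thus $\Sigma$ is not of contact type.
\end{Example}

\subsection{Plugs}
Let $(W,\sigma_W)$ be a symplectic manifold. Equip $\R^2\times W$, with
coordinates $(t,e,w)$, with the form $de\wedge dt+\sigma_W$. The characteristics
of $\{e=0\}$ are the lines parallel to $\p_t$. By a \emph{plug trapping}
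$w_0\in W$ we mean a cooriented hypersurface $P\subset\R^2\times W$ with the
following properties.

\begin{enumerate}
\item[P1.] $P$ coincides with $\{e=0\}$ outside a compact set, and is isotopic to
it with compact support.
\item[P2.] The function $t$ is non-decreasing along the characteristics of $P$,
and none of them is closed.
\item[P3.] A characteristic which runs from $t\ll0$ to $t\gg0$ has the same value
of $w$ at its two ends.
\item[P4.] The characteristic which begins with $w=w_0$ at $t\ll 0$ never reaches
$t\gg0$.
\end{enumerate}

A \emph{box} for $P$ is a compact product
$\mathcal B=[t',t'']\times[-R,R]\times W'$ whose interior contains the set where
$P$ differs from $\{e=0\}$.

\begin{Lemma}
\label{lemma:insert}
Let $\Sigma$ have finitely many closed characteristics $\gamma_j$. For each $j$,
let $P_j$ be a plug trapping a point $w_j$, and let $\Phi_j$ be an embedding of a
box for $P_j$ into $\R^{2n}$ which is symplectic up to a positive constant factor.
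Assume that the images are disjoint, that $\Phi_j^{-1}(\Sigma)=\{e=0\}$, and that
$\Phi_j$ sends the segment $\{e=0,\ w=w_j\}$ into $\gamma_j$. Then the
hypersurface obtained by replacing $\{e=0\}$ with $P_j$ in each box has no closed
characteristics.
\end{Lemma}

\begin{proof}
Suppose that $\gamma$ is a closed characteristic of the new hypersurface. By (P2),
it is not contained in a box. The side boundary of a box is a union of
characteristics. So $\gamma$ can only cross a box from the bottom to the top, and
by (P3) the value of $w$ is the same at both ends. Replacing each crossing by a
straight segment, we obtain a closed characteristic of $\Sigma$, i.e., one of the
$\gamma_j$. Then $\gamma$ enters the $j$th box at $w_j$, which contradicts (P4).
\end{proof}

We now describe the setting in which we need a convex plug. Let $m=n-3\geq 1$.
Introduce linear coordinates
$$
(t,r,y,u,v)\in\R\times\R\times\R^4\times\R^m\times\R^m,\qquad
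\sigma=dr\wedge dt+\sigma_y+du\wedge dv,
$$
where $\sigma_y$ is the standard form on $\R^4$. Let $U$ be the span of the
vectors $\p_{u_i}$, and let
$$
H_0=r+\tfrac12|u|^2 .
$$
The flow of $H_0$ is $\dot t=1$, $\dot v=u$. It is rectified by the coordinates
$(t,e,y,\alpha,\beta)$, where
\begin{equation}
\label{eq:coord}
e=H_0,\qquad\beta=v-tu,\qquad\alpha=v-(t-1)u .
\end{equation}
In other words, $\beta$ and $\alpha$ are the values of $v$ on the orbit at the
times $0$ and $1$. A direct computation gives
$\sigma=de\wedge dt+\sigma_y+d\alpha\wedge d\beta$. This identifies $\R^{2n}$ with
$\R^2\times W$, where $W=\R^4\times\R^{2m}$ and $w=(y,\alpha,\beta)$.

\begin{Proposition}
\label{prop:plug}
There is a plug $P\subset\R^2\times W$ trapping $w=0$ which is $U$-convex as a
hypersurface in the linear space with coordinates $(t,r,y,u,v)$.
\end{Proposition}

The proof is given in Section \ref{sec:plug}.

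\begin{proof}[Proof of Theorem \ref{thm:U}]
All isotropic subspaces of a given dimension are equivalent under the linear
symplectic group. So, in standard coordinates $(p,q)$, we may assume that
$$
U\subset\{q=0,\ p_1+\dots+p_n=0\}.
$$
Let $\Sigma=\{H=0\}$, where $H=\sum(p_j^2+q_j^2)/a_j-1$ and the positive numbers
$a_j$ have pairwise irrational ratios. This ellipsoid is $U$-convex. Its closed
characteristics are the $n$ coordinate circles $\gamma_j$. Choose a point
$x_j\in\gamma_j$ with $p=0$. The vector $X_H(x_j)$ is a multiple of $\p_{p_j}$. It
does not lie in $U$, and together with $U$ it spans an isotropic subspace.

Fix $j$. Take a basis of $U$ which is orthonormal for $\Hess H$. Complete this
basis and $X_H(x_j)$ to a symplectic basis of $\R^{2n}$. We obtain affine
coordinates $(t,r,y,u,v)$ as above, centered at $x_j$, in which $\p_t=X_H(x_j)$
and $U$ is spanned by the $\p_{u_i}$. In these coordinates $H=r+Q$, where $Q$ is a
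quadratic form whose restriction to $U$ is $|u|^2/2$.

Consider the dilation
$$
D_\lambda(t,r,y,u,v)=(\lambda^2t,\ \lambda^2r,\ \lambda^2y,\ \lambda u,\
\lambda^3v).
$$
It preserves $U$, and $D_\lambda^*\sigma=\lambda^4\sigma$. Every monomial of $Q$
other than those quadratic in $u$ has weight at least three. Therefore
$H_\lambda=\lambda^{-2}H\circ D_\lambda$ extends to a polynomial in $\lambda$
whose value at $\lambda=0$ is the function $H_0$ introduced above.

Let $P$ be the plug from Proposition \ref{prop:plug}, and let $\mathcal B$ be a
box for it. For small $\lambda$, define $\Phi_\lambda\colon\mathcal B\to\R^{2n}$
by
$$
\Phi_\lambda(t,e,y,\alpha,\beta)=\varphi^t_{H_\lambda}
\big(0,\ r_\lambda,\ y,\ \alpha-\beta,\ \beta\big).
$$
Here $\varphi^t_{H_\lambda}$ is the flow of $H_\lambda$, and
$r_\lambda=r_\lambda(e,y,\alpha,\beta)$ is determined, by the implicit function
theorem, from the condition that $H_\lambda=e$ at the starting point. Then
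$H_\lambda\circ\Phi_\lambda=e$, and $\Phi_\lambda$ sends $\p_t$ to
$X_{H_\lambda}$. The form $\Phi_\lambda^*\sigma$ restricts to $\sigma_W$ on
$\{t=0\}$. It follows that $\Phi_\lambda^*\sigma=de\wedge dt+\sigma_W$.

The map $\Phi_0$ is the change of coordinates \eqref{eq:coord}, and
$\Phi_\lambda\to\Phi_0$ in the $C^\infty$-topology as $\lambda\to 0$. Hence, for
small $\lambda$, the map $\Phi_\lambda$ is an embedding and the compact
hypersurface $\Phi_\lambda(P\cap\mathcal B)$ is $U$-convex. Its image under
$D_\lambda$ is then $U$-convex too. The embedding $D_\lambda\Phi_\lambda$ sends
the segment $\{e=0,\ w=0\}$ into $\gamma_j$, and its image shrinks to $x_j$ as
$\lambda\to0$.

Doing this for all $j$ and applying Lemma \ref{lemma:insert}, we obtain a
$U$-convex hypersurface without closed characteristics. It differs from the
ellipsoid only in small neighborhoods of the points $x_j$, and it is isotopic to
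the ellipsoid by (P1).
\end{proof}

\section{Construction of the plugs}
\label{sec:plug}

\subsection{The function $g$}
Fix $k\geq 2$ and a vector $\nu\in\R^k$ with rationally independent components.
Choose smooth functions $\psi,\chi\colon[0,\infty)\to[0,1]$, with $\psi$
non-decreasing, such that
$$
\psi(N)=N,\ \ \chi(N)=1\ \text{ for }N\leq\tfrac12,\qquad
\psi(N)=1,\ \ \chi(N)=0\ \text{ for }N\geq1 .
$$
For $(\tau,e,I)\in\R\times\R\times\R^k$ and $A,B\geq0$, set
\begin{equation}
\label{eq:g}
g=e\,\psi(N)+\eps_0\,\chi(N)\,(\nu\cdot I+A-B),\qquad N=\tau^2+e^2+|I|^2+A+B .
\end{equation}
Subscripts will denote partial derivatives.

\begin{Lemma}
\label{lemma:g}
For small $\eps_0>0$ the following hold.
\begin{enumerate}
\item[G1.] $g=e$ when $N\geq1$, and $g=0$ when $e=0$, $I=0$ and $A=B=0$.
\item[G2.] $g_e>0$ except at the origin. At the origin, $g_e=g_\tau=0$ and
$g_I=\eps_0\nu$.
\item[G3.] There is $\varkappa>0$ such that $g_e+\varkappa g_A>0$ and
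$g_e-\varkappa g_B>0$ everywhere.
\end{enumerate}
\end{Lemma}

\begin{proof}
(G1) is clear. For $N\leq1/2$ we have $g=eN+\eps_0(\nu\cdot I+A-B)$, and hence
$g_e=N+2e^2$. For $N\geq1/2$ we have $g_e\geq 1/2-O(\eps_0)$. This proves (G2). At
the origin $g_A=\eps_0$ and $g_B=-\eps_0$. So on a neighborhood of the origin (G3)
holds for every $\varkappa>0$. Outside this neighborhood, $g_e$ is bounded away
from zero while $g_A$ and $g_B$ are bounded. Thus (G3) holds for small
$\varkappa$.
\end{proof}

\subsection{A symmetric plug}
Let $\mu>0$ and $m\geq0$. Let $W=Y\times\R^{2m}$, where $\R^{2m}$ carries the form
$d\alpha\wedge d\beta$. We assume that the symplectic manifold $Y$ contains an
open set $\{|I|<2\mu\}\times T^k$ on which the form is $dI\wedge d\theta$. Put
\begin{equation}
\label{eq:G}
G(\tau,e,w)=\mu\,g\big(\tau,\ e/\mu,\ I/\mu,\ \varkappa|\alpha|^2/2,\
\varkappa|\beta|^2/2\big)
\end{equation}
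over this open set, and $G=e$ elsewhere. For $t_-<t_+$ and
$0<\delta<(t_+-t_-)/8$, define
\begin{equation}
\label{eq:F}
F(t,e,w)=
\begin{cases}
\ \ G\big((t-t_-)/\delta,\ e,\ w\big)&\text{for }t\leq(t_-+t_+)/2,\\
-G\big((t_+-t)/\delta,\ -e,\ w\big)&\text{for }t\geq(t_-+t_+)/2 .
\end{cases}
\end{equation}
By (G1), $F$ is smooth and equal to $e$ outside a compact set.

\begin{Lemma}
\label{lemma:symmetric}
The level $\{F=0\}$ is a plug trapping every point $w$ with $I=0$ and
$\alpha=\beta=0$.
\end{Lemma}

\begin{proof}
By (G2), $F_e>0$ outside the two tori
$$
T_\pm=\{t=t_\pm,\ e=0,\ I=0,\ \alpha=\beta=0\}.
$$
On these tori $dF=\mp\eps_0\,\nu\cdot dI\neq0$. Hence none of the functions
$\lambda F+(1-\lambda)e$, $\lambda\in[0,1]$, has a critical point. Their zero sets
give the isotopy required in (P1).

Along the flow of $F$ we have $\dot t=F_e\geq0$. A closed orbit would therefore
lie in one of the tori $T_\pm$. There the flow is $\dot\theta=\mp\eps_0\nu$, which
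has no closed orbits. This proves (P2).

The involution $\iota(t,e,w)=(t_-+t_+-t,\,-e,\,w)$ is symplectic and satisfies
$F\circ\iota=-F$. So it preserves the level $\{F=0\}$ and reverses the flow on it.
An orbit passing through the plug crosses $\{t=(t_-+t_+)/2\}$. It does so at a
point with $e=0$, which is fixed by $\iota$. Hence the orbit is invariant under
$\iota$, and (P3) follows.

Finally, consider the set $\{e=0,\ I=0,\ \alpha=\beta=0\}$. By (G1), $F$ vanishes
on it, and hence so does $F_t$. The derivatives of $F$ in $\theta$, $\alpha$ and
$\beta$ vanish there too. Thus this set is invariant under the flow. On it,
$\dot t$ is a smooth function of $t$ which vanishes at $t=t_-$. This gives (P4).
\end{proof}

\subsection{Proof of Proposition \ref{prop:plug}}
We apply Lemma \ref{lemma:symmetric} with $k=2$, $\mu=1$, $Y=\R^4$, $t_-=0$ and
$t_+=1$. As $(I,\theta)$ we take symplectic polar coordinates on $\C^2$, with the
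center chosen and $I$ shifted so that $I=0$ at $y=0$ and the chart contains
$\{|I|<2\}$. Let $\mathcal C\subset W$ be a compact set such that $G=e$ unless
$|\tau|\leq1$ and $w\in\mathcal C$.

The idea is as follows. By \eqref{eq:coord}, moving along $U$ at the time $t=0$
changes $\alpha$ and fixes $\beta$. At the time $t=1$ it changes $\beta$ and fixes
$\alpha$. The term $A-B$ in \eqref{eq:g} is convex in $\alpha$, and its negative,
which appears in the mirror half, is convex in $\beta$. So it has the right sign
in both halves. However, the background term $|u|^2/2=|\alpha-\beta|^2/2$ is not
centered at $\alpha=0$ or $\beta=0$. We correct this by a symplectomorphism.

Choose compactly supported functions $K_0,K_1\colon W\to\R$, both equal to
$\alpha\cdot\beta$ near $\mathcal C$, such that
\begin{equation}
\label{eq:K}
\|\p_\alpha^2K_0\|\leq\tfrac12\quad\text{and}\quad\|\p_\beta^2K_1\|\leq\tfrac12 .
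\end{equation}
For instance, take $K_0=\zeta_1(\alpha/\ell)\,\zeta_2(y,\beta)\,\alpha\cdot\beta$
with cut-off functions $\zeta_1,\zeta_2$ and $\ell$ large. Then
$\p_\alpha^2K_0=O(1/\ell)$. The function $K_1$ is defined in the same way with
$\alpha$ and $\beta$ interchanged. Choose also a function $b(\tau)$ supported in
$(-4,4)$ with $|b'|\leq1$ and $b'=1$ near $[-1,1]$.

Let $\Theta$ be the time-one flow of the Hamiltonian
$$
-\delta\,b(t/\delta)\,K_0(w)-\delta\,b\big((t-1)/\delta\big)\,K_1(w).
$$
For $t=\delta\tau$ with $|\tau|\leq4$, it is given by
$$
\Theta(t,e,w)=\big(t,\ e+b'(\tau)K_0(w),\ \varphi_{K_0}^{-\delta b(\tau)}(w)\big).
$$
The same formula with $K_1$ in place of $K_0$ holds for $t=1+\delta\tau$. For all
other $t$, and for $w$ outside the supports of $K_0$ and $K_1$, the map $\Theta$
is the identity. Since $\Theta$ is symplectic and preserves $t$, the hypersurface
$$
P=\{F\circ\Theta=0\}
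$$
is again a plug trapping $w=0$. We claim that it is $U$-convex when $\delta$ is
small.

Where $|t|\geq4\delta$ and $|t-1|\geq4\delta$, and also where $w$ lies outside the
supports of $K_0$ and $K_1$, the function $F\circ\Theta$ is $H_0$. There is
nothing to prove at these points. In the two remaining regions we use the
coordinates $(\tau,r,y,u,v)$ with $|\tau|\leq 4$. Condition \eqref{eq:Uconvex}
involves only derivatives in $u$, so it is not affected by replacing $t$ with
$\tau$. In these coordinates the part of $P$ in question stays in a fixed compact
set, and $F\circ\Theta$ converges in $C^\infty_{\mathrm{loc}}$ as $\delta\to0$. It
is therefore enough to verify \eqref{eq:Uconvex} for the two limit functions.

\emph{The region $t=\delta\tau$.} The limit function is
$$
f_0=G\Big(\tau,\ r+\tfrac12|\alpha-\beta|^2+b'(\tau)K_0(y,\alpha,\beta),\
y,\alpha,\beta\Big),\qquad\beta=v,\quad\alpha=v+u .
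$$
Thus differentiation in $u$ is differentiation in $\alpha$. If
$(\tau,w)\notin[-1,1]\times\mathcal C$, then near this point
$f_0=r+|u|^2/2+b'K_0$. Its Hessian in $u$ is positive definite by \eqref{eq:K}.

If $(\tau,w)\in[-1,1]\times\mathcal C$, then $b'K_0=\alpha\cdot\beta$ near this
point, and the second argument of $G$ is $r+|\alpha|^2/2+|\beta|^2/2$. With the
other variables fixed, $f_0=h(|\alpha|^2/2)$ for a function $h$ of one variable.
By (G3),
$$
h'=g_e+\varkappa g_A>0 .
$$
(Over the points $y$ outside the chart, $G=e$ and $h'=1$.) If $\xi\neq 0$ and
$\p_\alpha f_0(\xi)=h'\,\alpha\cdot\xi=0$, then $\alpha\cdot\xi=0$, and hence
$$
\p_\alpha^2f_0(\xi,\xi)=h'|\xi|^2+h''(\alpha\cdot\xi)^2=h'|\xi|^2>0 .
$$

\emph{The region $t=1+\delta\tau$.} Now the limit function is
$$
f_1=-G\Big(-\tau,\ -r-\tfrac12|\alpha-\beta|^2-b'(\tau)K_1(y,\alpha,\beta),\
y,\alpha,\beta\Big),\qquad\alpha=v,\quad\beta=v-u .
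$$
Outside $[-1,1]\times\mathcal C$ it equals $r+|u|^2/2+b'K_1$, and we use
\eqref{eq:K} again. Near $[-1,1]\times\mathcal C$, with the other variables fixed,
$f_1=h(|\beta|^2/2)$. By (G3),
$$
h'=g_e-\varkappa g_B>0,
$$
and we conclude as before. This proves Proposition \ref{prop:plug}, and with it
Theorems \ref{thm:U} and \ref{thm:counter}. \qed

\subsection{Proof of Theorem \ref{thm:star}}
Let $\Sigma$ be an irrational ellipsoid centered at the origin, with its standard
contact form. Through one point of each of its $n$ closed characteristics pass a
small Legendrian torus $T^k$, where $k=n-1\geq2$. We take these tori to be
disjoint. By the Legendrian neighborhood theorem, \cite{Ge}, near each torus there
are coordinates $(t,I',\theta)$ in which the contact form is $dt+I'\cdot d\theta$
and the torus is $\{t=0,\ I'=0\}$.

Identify $\R^{2n}\smallsetminus\{0\}$ with the symplectization of $\Sigma$, and
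denote the conformal factor by $1+e$. Set $I=(1+e)I'$. In the coordinates
$(t,e,I,\theta)$ the Liouville form is $(1+e)\,dt+I\cdot d\theta$. So
$\sigma=de\wedge dt+dI\wedge d\theta$, and the radial Liouville field is
$$
Z=(1+e)\,\p_e+I\cdot\p_I .
$$
The closed characteristic contains a segment
$\{e=0,\ I=0,\ \theta=\mathrm{const}\}$. Insert the plug \eqref{eq:F} with $m=0$.
Take $\mu$, $\delta$ and $t_+=-t_-$ so small that the plug fits into the chart. By
Lemmas \ref{lemma:symmetric} and \ref{lemma:insert}, the resulting sphere
$\Sigma_1$ has no closed characteristics. More generally, let $\Sigma_\lambda$ be
the hypersurface defined in the charts by $F^\lambda=\lambda F+(1-\lambda)e$,
$\lambda\in[0,1]$. This is a smooth family.

Put $A=B=0$ and $g^\lambda=\lambda g+(1-\lambda)e$. We claim that
\begin{equation}
\label{eq:radial}
|I\cdot g^\lambda_I|\leq C\,g^\lambda_e\quad\text{on }\{g^\lambda=0\},
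\end{equation}
with $C$ independent of $\lambda$. For $N\geq1/2$ this holds because $g^\lambda_e$
is bounded away from zero. For $N\leq1/2$, set $M=\lambda N+1-\lambda$, so that
$g^\lambda_e\geq M$. On the zero level, $\lambda\eps_0\,\nu\cdot I=-eM$.
Therefore
$$
|I\cdot g^\lambda_I|=\big|2\lambda e|I|^2-eM\big|\leq3M,
$$
which proves \eqref{eq:radial}.

It follows from \eqref{eq:G}, \eqref{eq:F} and \eqref{eq:radial} that in both
halves of the plug
$$
dF^\lambda(Z)\geq(1-\mu-C\mu)\,F^\lambda_e\quad\text{on }\Sigma_\lambda .
$$
Choose $\mu<1/(1+C)$. Then $Z$ is transverse to $\Sigma_\lambda$ and points
outward everywhere if $\lambda<1$. For $\lambda=1$ the same is true outside the
tori $T_\pm$. A ray all of whose intersections with a closed hypersurface are
transverse and outward meets it exactly once. Along a ray through a point of
$T_\pm$ we have $t=t_\pm$ and $I=0$. So $F=e\,\psi(e^2/\mu^2)$ on this ray, which
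vanishes only at $e=0$. Hence every ray meets $\Sigma_1$ exactly once, and
$\Sigma_1$ is the $C^\infty$-limit of the strictly star-shaped hypersurfaces
$\Sigma_\lambda$ as $\lambda\to1$. \qed

\end{document}
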